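# An Asymptotic Hasse–Weil Bound on the Length of Linear Codes with Bounded Singleton Defect

Claude

*Autonomous unpublished manuscript*

**Abstract.** An algebraic geometry code of fixed genus over $\mathbb F_q$ has bounded Singleton defect, and the Hasse–Weil bound limits its length to $(1+o(1))q$. We show that this length bound holds without assuming a curve. Suppose that a linear $[n,k]_q$ code and its dual have Singleton defect at most a fixed $s$, and that $\min(k,n-k)\ge q^{1-o(1)}$. Then $n\le(1+o(1))q$. The result holds in every characteristic, and the coefficient $1$ is optimal. It implies the near-MDS conjecture at every fixed rate over large fields, and its asymptotic form in all dimensions. The proof constructs a curve from the code.

**Index Terms:** MDS codes, Near-MDS codes, Singleton defect, Algebraic geometry codes, Function fields.

## I. Introduction

The Singleton defect of a linear $[n,k,d]_q$ code is $n-k+1-d$. We call $C$ an *$s$-code* if both $C$ and $C^\perp$ have defect at most $s$. These are the codes of genus at most $s$ of Tsfasman and Vlăduţ [1]. The $0$-codes are the MDS codes, and the remaining $1$-codes are the near-MDS codes. A curve of genus $g$ produces $g$-codes, of length at most $q+1+2g\sqrt q$. It is natural to ask whether any other construction gives substantially longer codes.

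For $s=0$ this is the subject of the MDS conjecture. Ball [2] settled it over prime fields, and Chen, Huang, Wu and Zhang [3] have recently given a proof for all fields.

A second line of work, going back to Munuera [4], assumes that the code comes from a curve. Han and Ren [5] bounded the length of elliptic MDS codes by $(1/2+o(1))q$. For genus two, Chen [6] obtained $2q/3+O(\sqrt q)$; that paper is our starting point. For fixed positive genus and large dimension and codimension, Chen, Hu and Ma [7] reached the coefficient $1/2$. In the same regime, Duan and Han [8] proved the bound $20g\sqrt q$ for MDS codes of genus $g\ge2$ and near-MDS codes of genus $g\ge3$. The constructions in [8], [9] show that this order is correct.

Much less is known for arbitrary codes with $s\ge1$. Counting zeros in a two-dimensional subcode gives, for $k\ge 2$,
$$n\le (s+1)(q+1)+k-2; \tag{1}$$
see [10], [11]. Together with duality, this yields only $n\le 2(s+1)(q+1)$. The near-MDS conjecture [12] predicts $n\le 2q+2$ for $s=1$ and $q\ge5$. It is recorded as open in [8].

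We prove that, for every fixed $s$,
$$n\le(1+o(1))\,q\qquad\text{whenever}\qquad \min(k,n-k)\ge q^{1-o(1)}.$$
Reed–Solomon codes show that the coefficient cannot be lowered. The bound follows from a structure theorem, Proposition 5. After few coordinates are deleted, a random shortening of such a code is a subcode of an algebraic geometry code of small genus.

Several ideas in the proof are adapted from other settings. Covering all configurations by few small sets is the container method [13], which was applied to planar arcs in [14]. Conditioning on samples to obtain near-independence is used as in [15]. The choice of a scale at which additive energy stops growing follows [16], and bounding a rank by random sampling follows [17]. Quadrics were used to recover the curve of an algebraic geometry code in [18]. We prove all the versions that we need.

Section II fixes notation. Section III derives the length bound from an auxiliary theorem on multipliers, whose proof occupies Section IV.

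## II. Preliminaries

### A. Codes and Their Shortenings

For a code $V$ of dimension $m$ and a coordinate $y$, let $v_y\in V^*$ be evaluation at $y$. Then $V$ is an $s$-code exactly when
$$\text{any } m-s \text{ of the } v_y \text{ are independent, and any } m+s \text{ of them span } V^*. \tag{2}$$
In particular, a nonzero word has fewer than $m+s$ zeros. For $m\ge s+2$ the $v_y$ define distinct projective points, which we call the *points of $V$*.

The *shortening* $V(-I)$ consists of the words vanishing on $I$, regarded on the coordinates outside $I$. If $|I|\le m-s$, it is an $s$-code of dimension $m-|I|$. A *random shortening* is given by a uniformly random set $I$ of the required size.

Throughout the proofs, $s$ is fixed and $C$ runs through a sequence of $[n,k]_q$ $s$-codes with
$$q\to\infty,\qquad N:=\min(k,n-k)\ge q^{1-o(1)}. \tag{3}$$
By (1), $n=O(q)$. An $s$-code is *long* if its redundancy is at least $N$. Thus $C$, $C^\perp$ and their shortenings are long. In a long code of dimension $m\ge s$,
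$$\text{a given proper subspace of } V^* \text{ contains a random } v_y \text{ with probability at most } 2m/N. \tag{4}$$

We always take $q$ sufficiently large, and *almost surely* means with probability $1-o(1)$. Implied constants may depend on $s$ and on fixed exponents. The function $\log$ and the entropy $H$ are taken to base $q$, while $\ln$ is the natural logarithm. We write $\mathbb P^{m-1}$ for $\mathbb P^{m-1}(\mathbb F_q)$.

### B. Products of Spaces of Functions

For spaces $A,B$ of $\mathbb F_q$-valued functions on a finite set, $AB$ is the span of all products $ab$. The next lemma is the linear form of Petridis's inequality [19], [20].

**Lemma 1.** *If $A\neq0$ and $\dim AB\le K\dim A$, then some nonzero subspace $X\subseteq A$ satisfies $\dim XB^j\le K^j\dim X$ for all $j$.*

*Proof.* Choose $X\ne0$ minimizing $K_0=\dim XB/\dim X$. We claim that $\dim XBW\le K_0\dim XW$ for every space $W$. Enlarge $W$ by one function $w$, and put $X'=\{x\in X:xw\in XW\}$. Then $\dim XW$ grows by $\dim X-\dim X'$. Meanwhile $\dim XBW$ grows by at most $\dim XB-\dim X'B\le K_0(\dim X-\dim X')$. The claim follows by induction. Apply it with $W=B^{j-1}$. ∎

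## III. Main Result

**Theorem 2.** *For every $s\ge0$ and $\delta>0$ there are $c>0$ and $q_0$ with the following property. If $q\ge q_0$, then every $[n,k]_q$ $s$-code with $\min(k,n-k)\ge q^{1-c}$ satisfies*
$$n\le(1+\delta)q.$$

**Corollary 3.** *There is $c>0$ such that, for large $q$, the near-MDS conjecture holds whenever $\min(k,n-k)\ge q^{1-c}$. Moreover, every near-MDS code with $2\le k\le n-2$ has $n\le 2q+q^{1-c}$.*

*Proof.* Take $s=\delta=1$. Outside the range of Theorem 2, apply (1) to the code or its dual. ∎

To prove Theorem 2, it suffices to show that (3) implies $n\le(1+o(1))q$.

### A. The Auxiliary Multiplier Theorem

For a Reed–Solomon code, multiplication by suitable rational functions carries a shortening back into the code. The following theorem finds nearly as many multipliers for an arbitrary long code.

**Theorem 4.** *There is $\varepsilon_0=\varepsilon_0(s)>0$ with the following property. Fix $\varepsilon>0$, and let $m=q^{\varepsilon+o(1)}$ and $m^{20}\le\ell\le q^{\varepsilon_0}$. Let $V$ be a random shortening of $C$ of dimension $\ell$, and let $V'$ be a random shortening of $V$ of dimension $m$. Almost surely there are a set $\Omega_0$, containing all but $2\ell^4$ coordinates of $V'$, and a space $\mathcal T$ of functions on $\Omega_0$, such that*
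$$\mathcal TV'\subseteq V\ \text{ on }\Omega_0,\qquad \dim\mathcal T\ge\ell-m^5.$$

### B. Constructing the Curve

We use the language of function fields from [21]. A *model of complexity $D$* for a code $V$ is a linear embedding of $V$ into a function field $F=\mathbb F_q(\varphi,\psi)$, with full constant field $\mathbb F_q$, such that:

1. $1,\varphi,\psi\in V$, and the plane curve $Z$ defined by $(\varphi,\psi)$ has degree at most $D$;
2. $V\subseteq\mathcal L(G)$ for a divisor $G$ of degree at most $D$;
3. for all but $D$ coordinates $y$, the functional $v_y$ is a multiple of evaluation at a place $P_y\notin\operatorname{supp}G$ centered at a smooth affine rational point of $Z$.

The coordinates in item 3 are called *ordinary*. Their places are distinct, and $F$ has genus at most $D^2$. In the rest of this section, the exponents in $m^{O(1)}$ are absolute constants.

**Proposition 5.** *Let $m=q^{\varepsilon+o(1)}$, with $\varepsilon>0$ fixed and sufficiently small. A random shortening $V'$ of $C$ of dimension $m$ almost surely has a model of complexity $m^{O(1)}$.*

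*Proof.* Apply Theorem 4 with $\ell$ a fixed power of $m$, and then apply Lemma 1. We obtain $0\ne X\subseteq\mathcal T$ with
$$\dim X(V')^i<2\dim X\le2\ell\qquad\text{for } i\le \ell/(3m^5). \tag{5}$$
A nonzero element of $X$ has fewer than $\ell+s$ zeros, because it multiplies some word of $V'$ to a nonzero word of $V$. Fix $0\ne f_0\in V'$. We draw two conclusions.

(a) *Any three words of $V'$ satisfy a nonzero homogeneous equation of degree $m^{O(1)}$ at all but $m^{O(1)}$ coordinates.* Take $\ell=m^{20}$ and $i=2m^{10}$. The ternary forms of degree $i$ span a space of dimension greater than $2\ell$. By (5), a nonzero one annihilates a given nonzero element of $X$.

(b) *An element $P\in(V')^i$ with $i=m^{O(1)}$ has either $m^{O(1)}$ zeros or $m^{O(1)}$ nonzero values.* Take $\ell\ge3m^5i$. If $P$ had $\ell+m+2s$ zeros and as many nonzero values on $\Omega_0$, then $Xf_0^i+XP$ would have dimension $2\dim X$, contrary to (5).

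Divide all words by $f_0$, and fix a nonconstant $\varphi\in V'$. It takes each value fewer than $m+s$ times. By (a) and (b), each $\psi\in V'$ satisfies an irreducible equation $G_\psi(\varphi,\psi)=0$ of degree $m^{O(1)}$ at all but $m^{O(1)}$ coordinates. By Bézout's theorem, $G_\psi$ is unique up to a scalar and absolutely irreducible. Choose $\psi$ so that the degree of $G_\psi$ in its second variable is maximal. Let $F$ be the function field of this curve.

Let $f\in V'$. The equations $G_\psi=G_f=0$ define a curve of degree $m^{O(1)}$ in three-space. One of its components contains $(\varphi,\psi,f)(y)$ for at least $N/m^{O(1)}$ coordinates $y$. Let $F_1\supseteq F$ be the function field of that component.

Some $\psi+\lambda f$ with $\lambda\in\mathbb F_q$ generates $F_1$ over $\mathbb F_q(\varphi)$. Indeed, a nongenerator is either fixed by a nontrivial embedding of $F_1$ over $\mathbb F_q(\varphi)$, or lies together with $\varphi$ in $F_1^p$, where $p$ is the characteristic. Each of these $m^{O(1)}$ possibilities excludes at most one $\lambda$. By Bézout's theorem, the minimal polynomial of the generator is $G_{\psi+\lambda f}$. Maximality now gives $F_1=F$.

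Hence $B(\varphi,\psi)f=A(\varphi,\psi)$ on the component, with $B(\varphi,\psi)\neq0$. A dimension count in Riemann–Roch spaces allows $\deg A,\deg B=m^{O(1)}$. By (b), this identity holds at all but $m^{O(1)}$ coordinates. Doing this for a basis of $V'$ gives the model. ∎

For a code $V\subseteq F$, let $F(V)$ be the field generated by the ratios of its elements. Let $G(V)$ be the least divisor with $V\subseteq\mathcal L(G(V))$.

Suppose that $V$ and a shortening $V'$ both have models of complexity at most $q^{1/100}$. A function with more zeros than its degree is zero. Hence the field of the model of $V'$ is identified with $F(V')$, compatibly with the ratios of words.

**Lemma 6.** *Let $V$ be a long code with a model of complexity $D<q$.*

1. *If $V_1$ is a shortening of $V$ of dimension at least $\ln^2q$, then $F(V_1(-z))=F(V_1)$ for all but $O(\ln q)$ coordinates $z$.*
2. *For all but $2D$ coordinates $z$, we have $G(V(-z))=G(V)-P_z$.*

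*Proof.* (1) Suppose that $z_1,\dots,z_t$ are exceptions, where $t=\lceil\log_2q\rceil$. Choose $f_i\in V_1$ vanishing at all of them except $z_i$. Start from $V_1(-\{z_1,\dots,z_t\})$ and adjoin the $f_i$ in turn. Each step properly enlarges the field of ratios, so the total degree is at least $2^t>D$. But a nonconstant ratio has degree at most $D$.

(2) Let $z$ be ordinary. Then $V(-z)$ contains $\varphi-\varphi(P_z)$ and $\psi-\psi(P_z)$. Their only common zero is $P_z$, and it is simple. For each $Q\in\operatorname{supp}G(V)$, the proper subspace $V\cap\mathcal L(G(V)-Q)$ contains $V(-z)$ for at most one $z$. ∎

### C. Completion of the Proof

*Proof of Theorem 2.* Let $m=\lfloor q^\varepsilon\rfloor$. Take $\varepsilon$ so small that Theorem 4 and Proposition 5 apply to all the powers of $m$ used below, with complexities at most $q^{1/100}$.

Let $V'=C(-I)$ be a random shortening of dimension $m$, with model $F=\mathbb F_q(\varphi,\psi)$ and $G=G(V')$. By the Hasse–Weil bound, $F$ has $(1+o(1))q$ rational places. All but $m^{O(1)}$ coordinates outside $I$ have distinct places $P_y$. We shall assign further distinct places to almost all of $I$. By Lemma 6(1), each of the finitely many random codes introduced below almost surely has a model with the same field $F$.

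*Step 1: places for $I$.* Let $x\in I$ be random. Then $C(-(I\setminus\{x\}))=V'+\langle f_x\rangle$ is a random shortening, and $x$ is a random coordinate of it. By Lemma 6(2), almost surely all but $o(k)$ elements $x\in I$ satisfy
$$f_x\in\mathcal L(G+P_x)\setminus\mathcal L(G)$$
for a rational place $P_x$.

Suppose that $t=\deg G+2$ disjoint pairs of such elements have equal places. The corresponding $2t$ functions lie in a Riemann–Roch space of dimension at most $\deg G+t+1<2t$. A linear relation among them gives a nonzero word, in a shortening of dimension $m+2t$, that vanishes at most coordinates. This contradicts (2). So, after discarding $o(k)$ elements of $I$, the places $P_x$ are distinct.

*Step 2: these places are new.* Call $x\in I$ *paired* if $P_x=P_y$ for an ordinary coordinate $y$ of $V'$. Suppose that, with probability bounded away from zero, a fixed positive fraction of $I$ is paired.

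Put $\ell=m^A$, where $A$ is a large absolute constant. Choose a random $R\subseteq I$ of size $\ell-m$, and put $V=C(-(I\setminus R))\subseteq F$. Let $V''=V(-B)$ be a random shortening of dimension $m^6$. By Theorem 4,
$$V_0=\{h\in V:\varphi h,\psi h\in V\}$$
has codimension at most $m^5$ in $V$.

The model of $V''$ assigns distinct places $Q_z$ to all but $m^{O(1)}$ of its coordinates $z$. The exponent here does not depend on $A$. Discarding $m^{O(1)}$ further coordinates, we may assume that each $Q_z$ is centered at a smooth affine point of the curve of $(\varphi,\psi)$.

Almost surely the coordinates in $B$ are ordinary for $V$, and their places are not poles of $\varphi$ or $\psi$. Then $h\in V_0\cap V''$ implies $\varphi h,\psi h\in V''$. Consequently
$$v_z(\varphi h)=\varphi(Q_z)v_z(h),\qquad v_z(\psi h)=\psi(Q_z)v_z(h) \tag{6}$$
for all $h\in V_0\cap V''$.

For fixed $z$, the three functionals $v_z(h)$, $v_z(\varphi h)$, $v_z(\psi h)$ span a subspace of $V_0^*$ that does not depend on $B$. Apply (4) to the elements of $B$ in turn. The probability that a nonzero member of this subspace vanishes on $V_0\cap V''$ is at most $2\ell^2/N$. Hence, almost surely, (6) holds on all of $V_0$ for every retained $z$ that is a paired element of $R$ or the partner of one. Almost surely, $B$ also avoids $R$ and these partners.

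Let $x\in R$ be paired with $y$, and suppose both are retained. Taking $h=1$ in (6) gives $Q_y=P_y$.

For all but $o(\ell)$ such $x$, the place $P_x$ is not a pole of any element of $V(-x)$. Indeed, that random code almost surely has only $\ell^{O(1)}$ poles, and $x$ is uniform given $R\setminus\{x\}$. For these $x$, the functional $v_x$ is a multiple of the leading coefficient at $P_x$. It is nonzero on $V_0$ for all but $m^5$ elements of $R$. Thus (6) gives $Q_x=P_x=P_y=Q_y$.

For large $A$, some paired $x\in R$ survives all these exclusions. This contradicts the distinctness of the $Q_z$. Therefore $n-o(q)$ coordinates have distinct rational places, and $n\le(1+o(1))q$. ∎

## IV. Proof of Theorem 4

Put $\beta_0=10^{-6}/(s+3)$. We first show that all long codes lie in few small sets of points. This forces quadratic relations on a typical shortening. The relations supply tangent spaces, and the tangent spaces force many shortenings to differ only by a scaling of the coordinates.

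### A. Containers for Long Codes

**Lemma 7.** *Fix $0<\eta\le1/10$, put $\theta=\eta/100$, and let $q^\theta\le m\le q^{\beta_0}$. Let $K\subseteq\mathbb P^{m-1}$ be the point set of a long code. Let $\nu$ be a probability measure on $\mathbb P^{m-1}$ whose nonzero values lie in $[q^{-3h},q^{-h}]$, where $h\ge1+\eta/2$. Choose independently $\kappa m$ uniform points of $K$ and $\lceil q^\theta\rceil$ points from $\nu$. If $\kappa=\kappa(s)$ is large enough, this list violates (2) with probability greater than $q^{-\theta}$.*

*Proof.* Assume the contrary, and put $t=s+1$.

*Step 1: small spans have small measure.* Call a tuple *thin* if its span has measure at most $tq^{-1-\eta/4}$. We claim that a tuple of at most $t$ samples from $\nu$ is thin with probability $1-O(q^{-\theta/2})$.

Fix $j<t$, and let $S_1,\dots,S_r$ be independent spans of $j$ samples, where $r=\lfloor q^{\theta/2}\rfloor$. By assumption, with probability $1-O(q^{-\theta/2})$ their sum is direct and has measure $o(1)$. Draw $u$ from $\nu$, conditioned to lie outside this sum. The projections of $u$ from $S_i$ and from $S_1+\dots+S_{i-1}$ together determine $u$. The chain rule therefore gives
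$$\sum_iH(u\mid u\bmod S_i)\le H(u)\le3h.$$
If $\langle S_i,u\rangle\setminus S_i$ has measure above $q^{-1-\eta/4}$, then $u$ contributes at least $h-1-\eta/4=\Omega(h)$ to the $i$th entropy. This event thus has probability $O(1/r)$ on average over $i$. Summing over $j$ proves the claim.

*Step 2: a collision estimate.* Let $B$ be a list of $m-2$ uniform points of $K$, and put $\Delta=m/(2t+4)$. Call $(B,u_0,\dots,u_j)$ *good* if:

- $B$ is independent;
- the $u_i$ lie outside $\langle B\rangle$, on a common hyperplane through $\langle B\rangle$;
- every nonzero linear relation among the entries involves more than $\Delta$ entries of $B$.

For fixed $u_0,\dots,u_j$, and with at most $\Delta/2$ entries of $B$ prescribed, we claim that
$$\Pr(\text{good})=O(N^{-j}). \tag{7}$$
The relation space of a good tuple has dimension $j$. It therefore has rank $j$ on at least $(\Delta/2)^j$ of the ordered $j$-tuples of unprescribed positions. The entries in such positions lie in the span of all the other entries. That span is proper and already contains $m-2-j$ other points of $K$, so each of these entries has $O(1)$ possible values. Summing over the at most $m^j$ tuples of positions proves (7).

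*Step 3: good tuples are common.* Choose $B$, and then $u_0$ from $\nu$. By (4), $(B,u_0)$ is almost surely independent. There are $q+1$ hyperplanes through $\langle B\rangle$. Hence $\Phi=\langle B,u_0\rangle\setminus\langle B\rangle$ has measure at least $1/(4q)$ with probability at least $3/4-o(1)$. In that case, draw $u_1,\dots,u_t$ from $\nu$ conditioned on $\Phi$.

The law of $(B,u_0,\dots,u_j)$ has density at most $(4q)^j$ relative to independent sampling. On the event that this tuple is good, (7) shows that the $u_i$, together with any one entry of $B$, have joint density at most $q^{o(1)}$.

Suppose that goodness first fails on adding $u_j$, through a relation with at most $\Delta$ entries of $B$. We show that each of the following cases has probability $o(1)$.

*Case 1: no entry of $B$ occurs.* Then $u_j\in\langle u_0,\dots,u_{j-1}\rangle$. By Step 1, this has probability at most $q^{o(1)-\theta/2}+4tq^{-\eta/4}$.

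*Case 2: at least two entries occur.* Fix $u_0,\dots,u_j$. Consider the vectors in their span that are combinations of at most $\Delta$ points of $K$. These vectors are spanned by at most $t+1$ of their number. Since $(t+2)\Delta\le m-s$, all the points of $K$ involved lie in one set of size at most $m$. Two entries of $B$ must lie in this set. By (7), applied to $u_0,\dots,u_{j-1}$, the probability is $O\big((4q)^jm^4N^{-2}N^{-(j-1)}\big)=o(1)$.

*Case 3: exactly one entry $b$ occurs.* Since $u_j\notin\langle B\rangle$, some earlier $u_i$ occur. Call one of them $u$ and the others $\mathbf w$. Then $u_j$ lies in
$$D_b(u)=\langle\mathbf w,u,b\rangle\setminus\big(\langle\mathbf w,u\rangle\cup\langle\mathbf w,b\rangle\big).$$
A point lies in $D_b(u)$ for $O(1)$ points $b\in K$. So only $O(\sqrt q)$ of these sets have measure above $q^{-1/2}$; call the others *small*.

For independent samples $\mathbf w,u,u'$, let $p$ be the probability that $(\mathbf w,u)$ is thin and $u'$ lies in a small $D_b(u)$. Case 3 has probability at most
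$$q^{o(1)}\big(q^{-\theta/2}+mq^{-1/2}+mp\big).$$

To bound $p$, sample $\mathbf w,u,\tilde u,u'_1,\dots,u'_{t+2}$. By convexity, all the triples $(\mathbf w,u,u_i')$ and $(\mathbf w,\tilde u,u_i')$ have the stated property with probability at least $p^{2t+4}$. The corresponding $2t+4$ points of $K$ lie in a space of dimension at most $2t+3$, so two of them coincide.

If they belong to different $u_i'$, then some $u_i'$ lies in one of $O(1)$ small sets determined by the other samples. If they belong to the same $u_i'$, then $\langle\mathbf w,u,b\rangle=\langle\mathbf w,\tilde u,b\rangle$. In that case either $\tilde u\in\langle\mathbf w,u\rangle$, which has probability at most $1/q$ by thinness, or $b\in\langle\mathbf w,u,\tilde u\rangle$, which again leaves $O(1)$ small sets for $u_i'$. Thus $p^{2t+4}=O(q^{-1/2})$. This suffices, since $m\le q^{\beta_0}$.

It follows that, under independent sampling, $(B,u_0,\dots,u_t)$ is good with probability at least $\frac12(4q)^{-t}$.

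*Step 4: the second moment.* Give each position of $B$ its own $\kappa$ samples. Let $\xi$ be the fraction of the $\kappa^{m-2}$ selections that form a good tuple with $u_0,\dots,u_t$. For large $\kappa$, two random selections share more than $\Delta/2$ positions with probability at most $e^{-m}$. By (7), $\mathbb E\xi^2=O(N^{-t})\,\mathbb E\xi$. Hence $\Pr(\xi>0)\ge q^{-o(1)}$. A good tuple has $m+s$ entries on a hyperplane, which contradicts our assumption. ∎

**Proposition 8.** *Fix $0<\eta\le1/10$, and let $q^\eta\le m\le q^{\beta_0}$. There are at most $q^{mq^\eta}$ subsets of $\mathbb P^{m-1}$, called containers, each of size at most $q^{1+4\eta}$, such that every long code of dimension $m$ has all its points in one container, in a suitable basis.*

*Proof.* Consider point sets of long codes that contain the standard basis. Let $\mathcal S(m,l)$ be the set of sequences of $l$ distinct nonbasis points taken from one such set. With $\theta=\eta/100$, we claim that for $q^\theta\le m\le q^{\beta_0}$ and all $l$,
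$$\log|\mathcal S(m,l)|\le(1+2\eta)l+O(mq^{27\theta}). \tag{8}$$

We use an induction of depth $O(1/\theta)$. First,
$$\log|\mathcal S(m,l)|\le q^{2\theta}l+D,\qquad D=\Theta(mq^{27\theta}). \tag{9}$$
This is trivial for $m<q^{2\theta}$. Otherwise, split the basis into $\lfloor q^\theta/2\rfloor$ nearly equal blocks. Each block gives a shortening, to which (8) applies. A point is determined by its blocks and one scalar per block, so (9) follows.

Put $w=\lceil D/q^{2\theta}\rceil$, $M=\lceil q^{6\theta}\rceil$ and $T=\lceil q^{18\theta}\rceil$. If $l\le w+TM$, then (9) implies (8). Otherwise, take a uniform element of $\mathcal S(m,l)$. Choose a point set $K$ containing it, as a function of its unordered entries.

Reveal the first $w$ entries. Then, in each of $T$ rounds, reveal $\kappa m$ independent uniform points of $K$ and $M$ further entries. Let $Z_i$ be the data after $i$ rounds, and let $u$ be an unrevealed entry. By (9) and exchangeability, $H(Z_T)=O(D)$ and $H(u\mid Z_0)\le2q^{2\theta}$. So some $i<T$ satisfies
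$$H(u\mid Z_i)-H(u\mid Z_{i+1})\le2q^{2\theta}/T.$$

Let $\nu$ be the law of $u$ given $Z_i$. Replace the $M$ entries of round $i+1$ by independent samples from $\nu$. By the chain rule, the true law has relative entropy at most $2Mq^{2\theta}/T$ with respect to the modified law. By Pinsker's inequality, their total variation distance is $o(q^{-4\theta})$. The true round violates (2) only through a repeated point, which has probability $O((m+M)^2/N)$.

Call a point *light* if its measure is below $q^{-1-\eta}$. Suppose that the light points have total measure at least $q^{-3\theta}$. The points with $-\log\nu$ above $2m$ have negligible measure. So one dyadic range of values of $-\log\nu$ among the light points has measure at least $q^{-4\theta}$. Almost surely it receives more than $q^\theta$ of the samples. By Lemma 7, the modified round then violates (2) with probability at least $q^{-\theta}/2$.

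It follows that $\Pr(u\text{ is light})\le2q^{-3\theta}$. Now encode the sequence by four pieces of data: $Z_i$, the positions of the light entries, the light entries using (9), and the remaining entries at cost $1+\eta$ each. This gives (8).

Finally, put $l=\lceil mq^{30\theta}\rceil$ and $Q=q^{1+3\eta}$, so that $|\mathcal S(m,l)|<Q^l$. For a prefix $\pi$, let $e(\pi)$ count its extensions in $\mathcal S(m,l)$. Its container consists of $\pi$, the standard basis, and the points $v$ with $e(\pi v)>e(\pi)/Q$.

Given $K$, start from the empty prefix and repeatedly append a point of $K$ outside the current container. This process stops before length $l$, since otherwise $1\le|\mathcal S(m,l)|Q^{-l}<1$. There are at most $lQ^l$ prefixes. ∎

For each long code, we fix one basis and one container as in Proposition 8.

**Lemma 9.** *Let $U$ be a container and $E\ge1$. There is a subset $A\subseteq U$, called an $E$-core, that contains all but at most $E$ points of every long code lying in $U$, and meets each hyperplane in at most $(|U|/E+1)(m+s)$ points.*

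*Proof.* Start with the empty set. As long as some code lying in $U$ has more than $E$ points outside the current set, add all its points. There are at most $|U|/E$ steps. ∎

### B. Sums of Rank-One Tensors

**Lemma 10.** *Fix $0<\eta\le\gamma\le1/50$. Let $q^{3\eta}\le m\le q^{\beta_0}$ and $mq^\eta\le w\le3mq^\eta$. Let $A,B\subseteq\mathbb P^{m-1}$ have size at most $q^{1+\gamma}$, and suppose that each hyperplane contains at most $q^\gamma$ points of $A$. Let $\mathcal X$ be the set of tensors $a\otimes b$ with $[a]\in A$ and $[b]\in B$.*

*Call a sequence in $\mathcal X$ $\mu$-spread if each hyperplane contains at most $\mu m$ of its first factors and at most $\mu m$ of its second factors. Suppose that at least $q^{(2-\gamma)w}$ sequences of length $w$ are $2$-spread and have the same sum. Then $B$ has a subset of size at least $q^{1-7\gamma}$ on which the quadratic forms span a space of dimension at most $mq^{4\eta}$.*

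*Proof.* *Step 1: choosing a scale.* Put $w_i=3^iw$ and $\mu_i=2(\ln q)^{2i}$. Let $q^{e_iw_i}$ be the number of $\mu_i$-spread sequences of length $w_i$ with the given sum. Note that $|\mathcal X|\le q^{3+2\gamma}$.

Take a uniform such sequence $X$, with partial sums $S_j$, and put $u(j)=H(X_{j+1}\mid X_1,\dots,X_j)$. The sequence is exchangeable. Hence $u$ is nonincreasing, and its mean is $e_i$.

Let $w_i/\ln q\le j\le w_i-w_i/\ln q$. We build a sequence of length $3w_i$ with the same sum. First sample $X_1,\dots,X_j$. Then alternate $w_i$ times between the laws of $S_{j+1}$ given $S_j$ and of $S_j$ given $S_{j+1}$, recording the increments. Finally sample the last $w_i-j$ entries given the current value of $S_j$. The new sequence has entropy at least
$$w_i\big(e_i+u(j)+u(w_i-1-j)\big).$$

By exchangeability, a given factor of each inserted increment lies in a given hyperplane with conditional probability at most $\mu_im\ln q/w_i$. Chernoff's bound and a union bound over the fewer than $q^m$ hyperplanes show that the new sequence is $\mu_{i+1}$-spread with probability at least $1-1/q$. Hence
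$$3e_{i+1}\ge e_i+u(j)+u(w_i-1-j)-O(1/\ln q). \tag{10}$$

Averaging over $j$ gives $e_{i+1}\ge e_i-O(1/\ln q)$. Since $e_i\le4$, some $i\le\ln\ln q$ satisfies $e_{i+1}\le e_i+o(1)$ and $e_i\ge2-\gamma-o(1)$. Fix this $i$, and from now on write $w$ for $w_i$.

By (10), $u(j)+u(w-1-j)$ exceeds its mean $2e_i$ by at most $o(1)$ in the stated range of $j$. It therefore equals $2e_i+o(1)$ for all but $o(w)$ indices. Among these indices, choose an increasing chain in $[w/\ln q,w/2]$ whose length and consecutive ratios tend to infinity. By monotonicity, $u(w-1-j)$ changes by $o(1)$ between two consecutive members. The larger of the two gives $x=wq^{-o(1)}$, with $x\le w/2+1$, such that
$$u(x-1)+u(w-x)\ge4-2\gamma-o(1), \tag{11}$$
$$H(\text{tail}\mid\text{head})=x\,u(w-x)-o(x). \tag{12}$$
Here the tail consists of the last $x$ entries, and the head of the others.

*Step 2: a subspace containing many directions.* Put $\sigma=1-5\gamma$. Call a probability measure $\nu$ on $\mathcal X$ *diffuse* if each factor lies in each hyperplane with probability at most $q^{-\eta/2}$. Call a tensor *light* if its direction, meaning the line it spans, has measure at most $q^{-\sigma}$.

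We claim that for some diffuse $\nu$, and some subspace $E$ of dimension at most $mq^{2\eta}$, the light tensors in $E$ have measure above $q^{-\eta/4}$. Suppose not.

The law of $X_x$ given its predecessors is diffuse. Let $\zeta$ be the probability that $X_x$ lies in their span. Then
$$u(x-1)\le(1-\zeta)(3+2\gamma)+\zeta(\sigma+1)+o(1). \tag{13}$$

Now condition on the head. The tail entries have a known sum and a common diffuse law $\nu$. Put $g=\lceil q^{\eta/4}\rceil$. Hide the $j$th tail entry at a uniform position $J_j$ in a list with $g-1$ independent samples from $\nu$. By (12), the mutual information between the positions and the lists is $o(x)$. Hence
$$\sum_jH(J_j\mid\text{lists},\text{head})\ge x\log g-o(x).$$

The $j$th tail entry lies in the span of the known sum and the other lists. This span has dimension at most $mq^{2\eta}$. By our supposition, the expected number of light entries of the $j$th list in it is $O(1)$. Therefore
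$$H(J_j\mid\text{lists},\text{head})\le\Pr(\text{the entry is not light})\log g+o(1).$$
So a tail entry is almost surely not light, and its direction has conditional entropy at most $\sigma+o(1)$.

Given the directions and the sum, the scalars of the tail range over an affine space whose dimension is the nullity of the tail. By exchangeability, the expected nullity is at most $\zeta x$. Thus (12) gives $u(w-x)\le\sigma+\zeta+o(1)$. Adding (13), we find that the left side of (11) is at most $3+2\gamma+\sigma+o(1)=4-3\gamma+o(1)$. This contradiction proves the claim.

*Step 3: quadratic forms.* The vectors $b$ with $\mathbb F_q^m\otimes b\subseteq E$ span a proper subspace. Remove the tensors with these second factors from the light tensors in $E$. On the remaining set, let $\mathcal C$ and $\mathcal U$ be the spaces of linear forms in the first and second factors. Then $\dim\mathcal C=m$ and $\dim\mathcal{CU}\le mq^{2\eta}$.

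By Lemma 1, some nonzero $f\in\mathcal C$ satisfies $\dim f\mathcal U^2\le mq^{4\eta}$. The support of $f$ has measure at least $q^{-\eta/4}/2$. Each second factor occurs there with at most $q^\gamma$ first factors, since these lie in a hyperplane. The support therefore contains at least $q^{\sigma-\gamma-\eta/4}/2\ge q^{1-7\gamma}$ distinct second factors. ∎

### C. Squares of Random Shortenings

**Proposition 11.** *Fix $0<\eta\le\beta\le\beta_0$, and let $q^{3\eta}\le m\le q^\beta$. Let $V$ be a random shortening of $C$ of dimension $m$. Almost surely, all but $q^{1-\beta}$ of its coordinates are covered by at most $q^{80\sqrt\beta}$ sets, on each of which $V^2$ has dimension at most $mq^{4\eta}$.*

*Proof.* Put $\gamma=11\sqrt\beta$, and use Proposition 8 with parameter $\eta/2$. From each container $U$, repeatedly remove subsets as in the conclusion of Lemma 10, until none remains. There are at most $q^{80\sqrt\beta}$ removals. Let $B(U)$ be the remainder. Suppose that, with probability bounded away from zero, $V$ has at least $q^{1-\beta}$ points in the remainder of its container.

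Put $w=2\lceil mq^\eta\rceil$. Choose at random, and disjointly, a set $I$ of $k-w+m$ coordinates, a set $R$ of $w-2m$ coordinates, and an ordered list $W$ of $w$ coordinates. Let $J$ be the complement of $I\cup W$.

The codes $C^\perp(-J)$ and $V=C(-(I\cup R))$ both have dimension $m$. Let $a_y$ and $b_y$ be their columns in the fixed bases, and let $U'$ and $U$ be their containers. Orthogonality gives
$$\sum_{y\in W}a_y\otimes b_y=0,$$
and this sequence is $2$-spread by (2).

Each value of the sequence has probability at most $q^{-(2-2\beta-o(1))w}$. Indeed, given $J$, the first factors determine $W$, which has $q^{(1-o(1))w}$ equally likely values. Given $I$ and $W$, the sequence determines $V|_W$. This determines $V$, because $C(-I)$ injects into $\mathbb F_q^W$. It therefore determines $R$, which has at least $q^{(1-2\beta-o(1))w}$ equally likely values.

All the $b_y$ lie in $B(U)$ with probability at least $q^{-(\beta+o(1))w}$. Let $A$ be a $q^{1-2\sqrt\beta}$-core of $U'$. More than $2\sqrt\beta\,w$ of the $a_y$ lie outside $A$ with probability at most $q^{-(4\beta-o(1))w}$, which is negligible in comparison.

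By the pigeonhole principle, fix $U$, $U'$, the positions with $a_y\notin A$, and the tensors in those positions. This costs a factor of at most $q^{(8\sqrt\beta+o(1))w}$. After deleting those positions, we have at least $q^{(2-\gamma)w}$ sequences with a common sum. Lemma 10 now contradicts the definition of $B(U)$. ∎

From now on, put $\beta=\beta_0$, $\beta'=(\beta/200)^2$ and $\varepsilon_0=\beta'/5$. Let $m$ and $\ell$ be as in Theorem 4. Consider a random chain of shortenings
$$C\supseteq V^+\supseteq V\supseteq V',$$
where $V^+$, $V$, $V'$ have dimensions $\ell^5$, $\ell$, $m$.

**Corollary 12.** *Almost surely there is a set $Y$ of at least $q^{1-\beta/2}$ coordinates, depending only on $V^+$, such that $(V')^2$ has dimension at most $m^{3/2}$ on $Y$ after at most $2q^{1-\beta}$ coordinates are deleted.*

*Proof.* Put $\eta=\varepsilon/30$ and $K=q^{4\eta}$. Proposition 11 with $\beta'$ gives a set $Y$ of the required size on which $\dim(V^+)^2\le K\ell^5$. By Lemma 1, there is $0\ne X\subseteq V^+$ with $\dim X(V^+)^2\le K^2\dim X$ on $Y$.

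Apply Proposition 11 with $\beta$ to $V'$, and intersect its covering sets with $Y$. Select sets $Y_1,Y_2,\dots$ among them as long as possible, subject to the following rule. Some $Q_j\in(V')^2$ must vanish on $Y_1,\dots,Y_{j-1}$ and have at least $\ell^5+s$ nonzero values on $Y_j$. The spaces $Q_jX$ then have dimension $\dim X$, and their sum is direct. So at most $K^2$ sets are selected.

The elements of $(V')^2$ vanishing on all selected sets form a subspace of codimension at most $K^3m\le m^{3/2}$. On any covering set, each of these elements has fewer than $\ell^5+s$ nonzero values. By averaging, their joint support there has size less than $2(\ell^5+s)$. Delete these supports and the uncovered coordinates. ∎

### D. Tangent Spaces

Let $P$ be a vector space and $\mathcal Q$ a subspace of $\operatorname{Sym}^2P$. For $0\ne u\in P^*$, put $P_u=\ker u$. Define the *tangent space* $T(u)\subseteq P^*$ as the annihilator of
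$$\{h\in P_u:\ hP\subseteq P_u^2+\mathcal Q\}.$$
It contains $u$. The defining condition need only be tested on one element of $P\setminus P_u$. Hence, if a linear map $\iota:P'\to P$ sends $\mathcal Q'$ into $\mathcal Q$, and $\iota^*u\ne0$, then
$$\iota^*T(u)\subseteq T(\iota^*u). \tag{14}$$

**Lemma 13.** *Suppose that $\mathcal Q$ has codimension at most $m^{3/2}$, and put $j=\lceil m^{3/4}\rceil$. Then there are no $j$ independent vectors $u_i$ with $\dim T(u_i)>2j$.*

*Proof.* Suppose that there are. Let $P_0$ be their common kernel, and let $f_1,\dots,f_j$ be dual to them. The space $f_iP_0$ lies in $P_{u_{i'}}^2$ for each $i'\ne i$. Modulo $P_{u_i}^2+\mathcal Q$, it has dimension at least $\dim T(u_i)-j>j$. Thus $\mathcal Q$ has codimension greater than $j^2$. ∎

Let $S$ be a random subset of $Y$ of size $3\ell^5$. For a shortening $P$ of $V^+$, take for $\mathcal Q$ the quadratic relations that hold on $S$, and write $T_z(P)=T(v_z)$.

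Call a shortening $V_1$ of $V^+$ *spanning* if the following holds for every $x$ with $m\le x\le\dim V_1$. Choose at random the set $S$, a shortening $P$ of $V_1$ of dimension $x$, and $\lfloor0.6x\rfloor$ coordinates $z$ of $P$. Then the spaces $T_z(P)$ span $P^*$ with probability at least $1/20$.

**Lemma 14.** *Almost surely, $V(-z)$ is spanning for at least $1/15$ of the coordinates $z$.*

*Proof.* Fix $V^+$, $S$ and $m\le x<\ell$. Let $P$ be a random shortening of $V^+$ of dimension $x+1$. Let $z_1,\dots,z_r$ be random coordinates of $P$, where $r=\lfloor0.6x\rfloor$. Put
$$P_i=P(-z_i),\qquad F_i=\sum_{j<i}T_{z_j}(P_i).$$
Call $i$ *open* if $F_i\ne P_i^*$.

Condition on $P_i$ and $z_1,\dots,z_{i-1}$, with $i$ open. Choose $0\ne h\in P_i$ annihilated by $F_i$. The coordinate $z_i$ is uniform among the $\ell^5-x$ coordinates on which $V^+$ was shortened to obtain $P_i$. Each choice gives $P=P_i+\langle f\rangle$, and these words $f$ are independent.

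If $T_{z_i}(P)$ annihilates $h$, then $hf\in P_i^2$ on $S$. By (2), multiplication by $h$ is injective on $V^+|_S$. So at most $x^2$ choices of $z_i$ have this property.

By this count and (4), the following holds outside an event of probability $O(\ell^{-2})$. For every open $i$, the vector $v_{z_i}$ lies outside $\sum_{j<i}T_{z_j}(P)$, and $T_{z_i}(P)$ does not restrict into $F_i$. By (14), each open index then increases the dimension of that sum by at least two. So at most $(x+1)/2$ indices are open.

For a uniform $i$, the spaces $T_{z_j}(P_i)$ with $j<i$ therefore span with probability at least $1/6-o(1)$. Note that $P_i$ is a random shortening of dimension $x$, and the $z_j$ are random coordinates of it.

Summed over $x$, the exceptional events have probability $O(1/\ell)$. So, for all but $o(1)$ of the pairs $(V,z)$, the spanning probability given $V(-z)$ is at least $1/7$ for every $x\le\ell-2$. For $x=\ell-1$ it is almost surely at least $1/7$ on average over $z$. It is therefore at least $1/20$ for more than $1/11$ of the coordinates $z$. ∎

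### E. Spaces of Linear Maps

For a space $\Lambda$ of linear maps $V^*\to\mathbb F_q^m$, its *rank at $z$* is $\dim\{L(v_z):L\in\Lambda\}$. We say that $L$ *sends $z$ into* a set $A\subseteq\mathbb P^{m-1}$ if $L(v_z)$ is nonzero and represents a point of $A$. By (2),
$$\text{rank at most one at }\dim V+s\text{ coordinates implies }\dim\Lambda\le\dim V+s. \tag{15}$$

**Lemma 15.** *Let $\lambda(m-1)\ge3$. Let $A\subseteq\mathbb P^{m-1}$ have at most $q^2$ points, with at most $q^\lambda/2$ on each hyperplane. Let $\mathcal F$ be a nonempty family of maps in $\Lambda$, each sending all but $E$ coordinates into $A$. Suppose that the subspace $\Lambda'\subseteq\Lambda$ maximizes $|\mathcal F\cap\Lambda'|\,q^{-\lambda\dim\Lambda'}$. Then $\Lambda'$ has rank at most one at all but $2E$ coordinates.*

*Proof.* Suppose that the rank at $z$ is $\rho\ge2$. By maximality, at most a fraction $q^{-\lambda(\rho-1)}$ of $\mathcal F\cap\Lambda'$ sends $z$ to any given point. If $\rho<m$, only $q^\lambda/2$ points of $A$ are possible, and if $\rho=m$, at most $q^2$ are possible. In both cases, at most half of these maps send $z$ into $A$. Double counting finishes the proof. ∎

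### F. Completion of the Proof

*Proof of Theorem 4.* Suppose that the conclusion fails with probability bounded away from zero. We can then fix $V^+$ and $V$ satisfying Lemma 14, such that for a positive proportion of the sets $R$, the code $V'=V(-R)$ satisfies Corollary 12 but not the theorem.

Almost every $R$ contains a coordinate $z$ with $V(-z)$ spanning. Hence, for one such $z$, the failing sets make up at least $1/q$ of the sets containing $z$. Replace $V$ by $V(-z)$ and $\ell$ by $\ell-1$. From now on, $V$ is spanning.

The *density* of a family of sets $R$ is its proportion among all $(\ell-m)$-sets of coordinates of $V$. Apply Proposition 8 with $\eta=\varepsilon/2$. We obtain a family $\mathcal F$ of failing sets, of density at least $q^{-m^2}$, whose codes $V(-R)$ share a container $U$ of size at most $qm^3$. Let $L_R:V^*\to\mathbb F_q^m$ be restriction to $V(-R)$, written in the fixed basis. We identify $R$ with $L_R$.

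*Step 1: density and dimension.* Put $\alpha=\log(N/2\ell^2)>0.999$. We claim that
$$\text{the } L_R \text{ in a space of dimension } \ell-x \text{ have density at most } q^{-\alpha(x-m)}. \tag{16}$$
The first components of these maps lie in a subspace of $V$ of dimension at most $\ell-x$. For each such $R$, this subspace contains a nonzero word vanishing on $R$. Impose the $\ell-m$ vanishing conditions of a random $R$ in turn. At least $x-m$ of them must fail to reduce a nonzero space. By (4), each fails with conditional probability at most $2\ell/N$. This proves (16).

Suppose that a subfamily of density at least $q^{-a}$ lies in a space of dimension at most $\ell+s$. By (16), the subspace in Lemma 15 has dimension $\ell-x$, where
$$x\le\frac{a+2m}{\alpha-\lambda},\qquad\text{and it retains density at least } q^{-a-\lambda(x+s)}. \tag{17}$$

Put $E=q^{1-\beta}$, and let $A$ be an $(E-\ell)$-core of $U$. It has at most $q^{2\beta}$ points on each hyperplane, and each $L_R$ sends all but $E$ coordinates into $A$.

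Call a space *clean* if it has rank at most one at all but $2E$ coordinates. The coordinates of larger rank are its *exceptions*. With $\lambda=1/100$, (17) gives a clean space retaining density at least $q^{-1.02a-m}$.

*Step 2: a clean space of large density.* Repeatedly remove from $\mathcal F$ a largest subfamily contained in a clean space. This exhausts $\mathcal F$, since one-dimensional spaces are clean. We claim that the first subfamily has density at least $q^{-m^{9/2}}$.

Suppose not. Group the removed subfamilies into $O(\ln q)$ classes according to density. For some $a\ge m^{9/2}$, at least $q^{a-m^2-1}$ of them have density between $q^{-1.01a}$ and $q^{-a}$. By (16), each of the corresponding clean spaces $\Lambda$ has dimension at least $\ell-1.02a$. For each $\Lambda$, fix one member $L_R$ of its subfamily. We shall merge many of these spaces.

Put $x=\min(\lceil1.03a\rceil,\ell)$. Choose at random:

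- the set $S$;
- a shortening $P=V(-J)$ of dimension $x$;
- sets $W_0$ and $W$ of $\lfloor0.6x\rfloor$ and $x+s$ coordinates of $P$.

For each given $\Lambda$, the following statements hold almost surely.

1. The sets $S,J,W_0,W$ avoid $R$ and the exceptions of $\Lambda$. Hence some nonzero $L\in\Lambda$, chosen as a function of $J$, vanishes on $J$. It defines a map $P^*\to\mathbb F_q^m$.
2. This map $L$ sends each coordinate of $W_0\cup W$ to the same point as $L_R$ does, and that point lies in $A$.
3. The space $\mathcal Q$ of quadratic forms vanishing at all $L_R(v_y)$, $y\in S$, has codimension at most $m^{3/2}$. This follows from Corollary 12. These forms also vanish at the $L(v_y)$, $y\in S$.
4. For $z\in W_0$, the tangent space at $L(v_z)$ defined by $\mathcal Q$ has dimension at most $3m^{3/4}$. This follows from Lemma 13.

Since $V$ is spanning, we can fix a choice for which the $T_z(P)$, $z\in W_0$, span $P^*$, and statements 1–4 hold for at least half of the spaces. We now pass to subfamilies of the resulting maps $L$, counted once for each space.

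First fix $\mathcal Q$, at a cost of a factor $q^{m^4}$. Then fix the points $L(v_z)$ for $z\in W_0$, at a cost of $q^{0.61x}$. By (14), the remaining maps send each $T_z(P)$ into a fixed space of dimension at most $3m^{3/4}$. They therefore lie in a linear space of dimension at most $3xm^{3/4}$.

Next fix the points $L(v_z)$ for $z\in W$, one at a time, cutting down this linear space accordingly. If its rank at $z$ is $m$, the cost is at most $q^2$ and the dimension falls by $m-1$. This happens $o(x)$ times. Otherwise the possible points lie in a hyperplane, and the cost is at most $q^{2\beta}$. The total cost is at most $q^{0.01x}$. By (15), the resulting space has dimension at most $x+s$.

Each $L$ sends all but $4E$ coordinates into $A$. Apply Lemma 15 with $\lambda=1/100$, at a further cost of $q^{(x+s)/100}$. At least
$$q^{a-0.64x-O(m^4)}\ge q^{0.33a}$$
maps remain, and their span has rank at most one at all but $8E$ coordinates.

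Consequently there are lines $\sigma_z\subseteq\mathbb F_q^m$ such that each surviving space $\Lambda$ maps $v_z$ into $\sigma_z$ for all but $11E$ coordinates $z$. By averaging, there is a set of $\ell+s$ coordinates on all of which at least half of these spaces do so. By (15), their sum has dimension at most $\ell+s$. Their subfamilies have total density at least $q^{-0.69a}$.

By Step 1, one clean space contains a part of these subfamilies of density greater than $q^{-a}$. This part was available when the first subfamily of the class was removed, contrary to the choice made at that time. The claim follows.

*Step 3: the multipliers.* The clean space from Step 2 has dimension at most $\ell+s$. Apply Lemma 15 to it once more, now with an $(\ell^4-\ell)$-core of $U$ and with $\lambda=1-3\log\ell$. The hyperplane condition holds because $\ell\ge m^{20}-1$. Moreover $\alpha-\lambda\ge\varepsilon$.

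By (17), we obtain a space $\Lambda'$ of dimension at least $\ell-O(m^{9/2})$. It contains some $L_R\in\mathcal F$ and has rank at most one at all but $2\ell^4$ coordinates. Let $\Omega_0$ be the set of coordinates outside $R$ where it has rank one.

For each $L\in\Lambda'$, there is a function $t_L$ on $\Omega_0$ with
$$L(v_y)=t_L(y)\,L_R(v_y)\qquad(y\in\Omega_0).$$
The components of $L$ are words of $V$, and those of $L_R$ form a basis of $V(-R)$. Hence $t_LV(-R)\subseteq V$ on $\Omega_0$. The map $L\mapsto t_L$ is linear, and it is injective by (2). Its image is a space $\mathcal T$ as required for $V(-R)$. This contradicts $R\in\mathcal F$. ∎

## V. Conclusion

In the range $\min(k,n-k)\ge q^{1-o(1)}$, allowing a bounded Singleton defect in a code and its dual does not increase the asymptotic maximal length beyond $q$. The reason is geometric: almost all coordinates of such a code correspond to distinct rational points of a curve of small genus.

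Three questions remain open. The error term here is $o(q)$, whereas algebraic geometry codes suggest $O(s\sqrt q)$. The exponent $c$ that the proof provides is very small, so the exact near-MDS conjecture is not settled here for small dimensions. Finally, the argument requires $s$ to be fixed, and it would be valuable to allow the defect to grow as a power of $q$.
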